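\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{mainconstruction}[theorem]{Main Construction}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\Mod}{\mathcal{M}od_\parallel}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
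\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dvol}{\mathrm{dvol}}

\title{Construction of vacuum spacetimes from wave maps into the moduli
space of metrics with parallel spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaluza--Klein theory predicts that the vacuum Einstein equations on a spacetime
with small Ricci-flat extra dimensions reduce to the Einstein equations coupled
to a wave map into the moduli space of the extra dimensions. If these are
curved, the reduction is in general not exact. We prove the prediction for all
closed manifolds with $b_1=0$ whose universal covering has a parallel spinor,
in particular for K3 surfaces and for Calabi--Yau, $G_2$- and
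$\mathrm{Spin}(7)$-manifolds. On every compact set, a globally hyperbolic
solution of the reduced system, however large, is a limit of exact vacuum
spacetimes with shrinking fibres. For a closed Cauchy hypersurface we assume
that there are no Killing initial data. The vacuum spacetimes are stable under
perturbations of their initial data that are polynomially small in the size of
the fibres.
\end{abstract}

\section{Introduction}

\subsection{Parallel spinors and extra dimensions}

Let $M$ be a closed, connected, oriented manifold of dimension $m$. A Riemannian
metric on $M$ is called \emph{structured} if its universal covering has a
non-zero parallel spinor. Structured metrics are Ricci-flat, and they include
all known closed Ricci-flat metrics. Their quotient by $\Diff_0(M)$ is a smooth
manifold $\Mod(M)$ of finite dimension \cite{AKWW}. Maps into this manifold are
of interest for two reasons.

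The first reason is geometric. Ammann, Kr\"oncke and M\"uller \cite{AKM} showed
that every curve in $\Mod(M)$ produces Lorentzian manifolds with a lightlike
parallel spinor. Ammann, Gl\"ockle and Kr\"oncke \cite{AGK} recently turned this
into a classification of pp-waves with closed wave fronts, including the vacuum
ones. In all these spacetimes the metric on $M$ depends on a single null
coordinate.

The second reason comes from physics and is among the motivations given in
\cite{AKM}. In a compactification such as \cite{CHSW}, spacetime is a bundle
$\pi\colon N\to B$ with fibre $M$, and the fibres have a very small diameter of
order $\ep$. An observer in $B$ sees a Lorentzian metric and a map
$\phi\colon B\to\Mod(M)$. One expects that the vacuum equations on $N$ become,
as $\ep\to0$, the Einstein equations on $B$ coupled to the wave map equation
for~$\phi$.

For a flat torus this is a classical identity, valid for every $\ep$. For curved
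fibres it is not. A moving modulus excites the infinitely many massive modes of
the fibre, see \cite{DFPS}. Moreover, the curvature of $N$ has size $\ep^{-2}$,
so the standard existence theory gives a life span of order $\ep$ only. The
rigorous results known to us concern small perturbations of a product.
Andersson, Blue, Wyatt and Yau \cite{ABWY} proved the global stability of
$\R^{1+n}\times M$ for $n\geq 9$. Huneau, Stingo and Wyatt \cite{HSW} treated
$\R^{1+3}\times S^1$, and Branding, Fajman and Kr\"oncke \cite{BFK} treated
torus-invariant perturbations of the Milne model times a torus. Apart from the
waves above and from warped products, we know of no earlier result that lifts a
large solution of the reduced system when $M$ is curved.

\subsection{The reduction theorem}

We assume from now on that $b_1(M)=0$ and $\dim B=n+1\geq3$. A \emph{family over
$B$} is a fibre bundle $\pi\colon N\to B$ with fibre $M$, together with
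structured metrics $g_b$ on the fibres that depend smoothly on $b\in B$. We
write $v(b)$ for the volume of $g_b$. A family defines a map
$\phi\colon b\mapsto[g_b]$ into $\Mod(M)$, up to monodromy. Conversely, every
smooth map into $\Mod(M)$ comes from a family locally, and also globally if
$\Diff_0(M)$ acts freely, as it does for K3 surfaces.

A family has a canonical horizontal distribution, see
Subsection~\ref{sub.fam}. We use it to regard $g$ as a tensor on $N$. A tensor
is called \emph{horizontal} if it vanishes whenever one of its arguments is
vertical.

Let $\gamma$ be a Lorentzian metric on $B$ and put
$\tilde\gamma=v^{2/(n-1)}\gamma$. The \emph{reduced system} is
\begin{equation}\label{eq.EW}
 \Ric(\tilde\gamma)=\phi^*\mathsf G,\qquad \tr_{\tilde\gamma}\nabla d\phi=0 .
\end{equation}
Here $\mathsf G$ is the $L^2$-metric on $\Mod(M)$, normalized as in
Appendix~\ref{app.wave}. Killing initial data (KIDs) are the elements of the
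cokernel of the linearized constraint equations of \eqref{eq.EW}, see
Definition~\ref{def.kid}. Their absence is the usual condition for linearization
stability \cite{Moncrief}.

\begin{theorem}\label{thm.main}
Let $(B,\gamma)$ be globally hyperbolic, and let $g$ be a family over $B$ such
that \eqref{eq.EW} holds. Assume that some spacelike Cauchy hypersurface
$\Sigma$ is non-compact or has no non-zero KID. Let $K\subset B$ be compact and
$\ell\in\N$. Then for all small $\ep>0$ there is a smooth Ricci-flat Lorentzian
metric $G_\ep$ on a neighbourhood of $\pi^{-1}(K)$ with
\begin{equation}\label{eq.exp}
 G_\ep=\pi^*\gamma+\ep^2(g+q)+O(\ep^4)\qquad\text{in }C^\ell(\pi^{-1}(K)),
\end{equation}
where $q$ is a horizontal tensor independent of $\ep$.

Conversely, let $\gamma$ be any Lorentzian metric and $g$ any family. If
Ricci-flat metrics satisfy \eqref{eq.exp} in $C^2$ over an open subset of $B$,
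then \eqref{eq.EW} holds on this subset.
\end{theorem}

No smallness or analyticity is assumed, and $K$ may be as large as one likes.
Main Construction~\ref{mainconstr} says more: the expansion can be continued to
any order, and it holds for all vacuum initial data in a neighbourhood of radius
$\ep^r$, for some $r$. The parallel spinor enters only through the stability and
the integrability of the fibres, stated in Theorem~\ref{thm.facts}.

We first solve the vacuum equations to any order in $\ep$. We then correct the
error, using estimates that lose a fixed power of $\ep$. This scheme is familiar
from adiabatic limits in elliptic problems, see Fine \cite{Fine} and the formal
series of Donaldson \cite{Donaldson}. Stuart \cite{Stuart} justified a moduli
space approximation for a hyperbolic gauge theory. The main point here is that
the linearized Einstein equations contain terms of size $\ep^{-2}$ and
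$\ep^{-1}$ but still satisfy a uniform energy estimate. The first kind of term
has a sign because of the parallel spinor. The second kind does not couple
massless modes to each other, for a reason of parity.

The article is organized as follows. Section~\ref{sec.prelim} contains
conventions and the facts that we quote. In Section~\ref{sec.ricci} we expand
the Ricci tensor of a collapsing metric, and in Section~\ref{sec.approx} we
construct approximate solutions. The vacuum constraint equations are solved in
Section~\ref{sec.constr} and the evolution equations in
Section~\ref{sec.energy}. Section~\ref{sec.main} contains the main construction
and examples. Two appendices supply standard material on the reduced system.

\section{Preliminaries}\label{sec.prelim}

\subsection{Conventions}

All objects are smooth and $B$ is connected. We use $\divv=\tr\nabla$ and
$\Delta=\tr\nabla^2$, and we identify vectors with $1$-forms. For a symmetric
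$2$-tensor $p$ let $\beta(p)=\divv p-\frac12d\tr p$. The linearization of the
Ricci tensor at a metric $g$ is
\begin{equation}\label{eq.linric}
 \Ric'(p)=\tfrac12\Delta_Lp+\tfrac12\Lie_{\beta(p)}g ,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian. If $g$ is Ricci-flat, then
$\Delta_L$ is the Einstein operator $\Delta_E=\nabla^*\nabla-2\mathring R$, and
both $\divv$ and $\tr$ intertwine it with $\nabla^*\nabla$. The symbol $*$
stands for a linear combination of contractions.

We put $\lambda=\ep^2$ and $N_A=\pi^{-1}(A)$ for $A\subset B$. Unless a norm is
named, $O(\cdot)$ is uniform over compact sets, together with all derivatives.
Constants never depend on $\ep$.

If $B$ is globally hyperbolic, we write $B=\R\times\Sigma$ and
$\gamma=-\alpha^2dt^2+\sigma_t$, where $\Sigma=\{t=0\}$ and all slices are
Cauchy hypersurfaces \cite{BS}. The future unit normal of the slices is $\nu$.
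A \emph{slab} is a set $U=D(\Omega)\cap\{|t|<T\}$, where $\Omega\subset\Sigma$
is open and relatively compact and $D$ is the domain of dependence. A slab is
open and relatively compact, and $\Omega$ is a Cauchy hypersurface in it.

\subsection{Some facts about structured metrics}

\begin{theorem}[\cite{Wang,DWW,AKWW}]\label{thm.facts}
Let $g$ be a structured metric on $M$ and $\cK_g=\ker\Delta_E$.
\begin{enumerate}[\rm(i)]
\item The operator $\Delta_E$ is non-negative.
\item The Ricci-flat metrics near $g$ are structured. Modulo $\Diff_0(M)$ they
form a smooth manifold with tangent space $\cK_g$. In particular $\dim\cK_g$ is
locally constant.
\end{enumerate}
\end{theorem}

Part (i) holds because a parallel spinor intertwines $\Delta_E$ with the square
of a twisted Dirac operator, see also \cite[Section~3]{AKM}.

As $b_1(M)=0$, the operator $\nabla^*\nabla$ is invertible on $1$-forms. Hence
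there are no Killing fields, and the elements of $\cK_g$ are divergence free
with constant trace. Let $\Pi$ be the $L^2$-orthogonal projection onto $\cK_g$.
It annihilates all tensors $\Lie_Zg$, and by \eqref{eq.linric} also the image of
$\Ric'$.

We need a chart. For small $\kappa\in\cK_g$, the implicit function theorem gives
a unique $g'$ near $g$ with $\Pi(g'-g)=\kappa$ that solves the Ricci-flat
equation in harmonic gauge relative to $g$, modulo $\cK_g$. Every Ricci-flat
metric near $g$ can be brought into this gauge, so $g'$ is Ricci-flat by (ii).
We write $g'=\mathfrak e_g(\kappa)$. This metric depends smoothly on
$(g,\kappa)$, and $\mathfrak e_g(\kappa)=g+\kappa+O(|\kappa|^2)$.

\subsection{Families and the reduced system}\label{sub.fam}

Let $g$ be a metric on the vertical bundle $\cV$ of $N$, and let $\cH$ be a
horizontal distribution. For a vector field $X$ on $B$ with horizontal lift
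$X^h$ put
\[
 \theta_X=\tfrac12\Lie_{X^h}g|_{\cV},\qquad S_X=g^{-1}\theta_X .
\]
With a local frame $(X_a)$ of $B$ we define the symmetric vertical tensor
\[
 \cT=\gamma^{ab}\,g\bigl(\Lie_{X_a^h}S_{X_b}-S_{\nabla_{X_a}X_b}
   +(\tr S_{X_a})S_{X_b}\bigr).
\]

Now let $g$ be a family. Adding a vertical field $Z$ to $X^h$ adds
$\frac12\Lie_Zg$ to $\theta_X$, and $Z\mapsto\divv\Lie_Zg$ is invertible on each
fibre. So there is exactly one $\cH$ with $\divv\theta_X=0$ for all $X$. This is
the gauge of \cite[Appendix~D]{AKM}, and we call it \emph{canonical}. For it,
the equation $\Ric'(\theta_X)=0$ reads $\Delta_E\theta_X=\nabla^2\tr\theta_X$.
Taking the trace we find
\[
 \theta_X\in\cK_g,\qquad \tr S_X=X\log v .
\]
The spaces $\cK_{g_b}$ form a vector bundle $\cK\to B$, and $\Pi$ has a smooth
kernel on $N\times_BN$. We write $\langle\cdot,\cdot\rangle$ for the fibre
average of the pointwise inner product. We define $\cE=(\cE_B,\cE_M)$ by
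\begin{equation}\label{eq.defE}
 \cE_B(\gamma,g)=\Ric(\gamma)-\nabla^2\log v-\langle\theta,\theta\rangle,
 \qquad \cE_M(\gamma,g)=-\Pi\cT .
\end{equation}
This is a section of $\bigodot^2T^*B\oplus\cK$. By Appendix~\ref{app.wave},
system \eqref{eq.EW} is equivalent to $\cE=0$. For sections $(e,\rho)$ of this
bundle we put
\begin{align*}
 \cB(e,\rho)&=v^{-1}\divv(ve)-\langle\rho,\theta\rangle
     -\tfrac12d(\tr e+\tr\rho),\\
 \cC(e,\rho)&=\bigl(e-\tfrac12(\tr e+\tr\rho)\gamma\bigr)(\nu,\cdot)\big|_\Sigma .
\end{align*}
Then $\cC(\cE)=0$ are the constraint equations of \eqref{eq.EW}. We shall see
that $\cB(\cE)=0$ is its Bianchi identity.

For a compactly supported section $u=(\dot\gamma,\kappa)$ and small $\tau$ let
\begin{equation}\label{eq.var}
 \gamma^\tau=\gamma+\tau\dot\gamma,\qquad g^\tau=\mathfrak e_g(\tau\kappa).
\end{equation}
If $\cE(\gamma,g)=0$, then
$\cE'u=\frac{d}{d\tau}|_{\tau=0}\,\cE(\gamma^\tau,g^\tau)$ defines a linear
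differential operator $\cE'$ on $\bigodot^2T^*B\oplus\cK$.

\begin{defin}\label{def.kid}
A \emph{KID} is a locally square integrable section $\xi$ of $TB|_\Sigma$ such
that $\int_\Sigma v\,\cC(\cE'u)(\xi)=0$ for all compactly supported $u$.
\end{defin}

\begin{lemma}\label{lem.linear}
Under the assumptions of Theorem~\ref{thm.main} the following holds.
\begin{enumerate}[\rm(a)]
\item Every KID with compact support vanishes.
\item Let $U$ be a slab, and let $(e,\rho)$ be a section over $B$ with
$\cB(e,\rho)=0$ on $U$. Then $\cE'u=(e,\rho)$ on $U$ for some compactly
supported $u$.
\end{enumerate}
\end{lemma}

The proof follows the usual treatment of linearized gravity and is given in
Appendix~\ref{app.linear}.

\subsection{The constraint map}\label{sub.constraint}

For a Riemannian metric $\bar g$ and a symmetric $2$-tensor $k$ let
\[
 \Phi(\bar g,k)=\Bigl(\tfrac12\bigl(\scal-|k|^2+(\tr k)^2\bigr),\;
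   \divv k-d\tr k\Bigr).
\]
For the data induced on a spacelike hypersurface, this is the Einstein tensor
evaluated on the unit normal. The formal adjoint $\Phi'^*$ of the linearization
acts on pairs $\xi=(f,Z)$ of a function and a vector field. Up to constant
factors and the invertible map $p\mapsto p-(\tr p)\bar g$, its two components
are
\begin{equation}\label{eq.adjoint}
 \Lie_Z\bar g+2fk,\qquad
 \nabla^2f+\nabla_Zk+k*\nabla Z+f\,(\bar g*\Ric+k*k)+\Phi*Z ,
\end{equation}
see \cite{CD,CS}. If derivatives of order $2$ of $f$ and of order $1$ of $Z$ are
counted as principal, then the symbol of $\Phi'^*$ is injective. So
$\Phi'\Phi'^*$ is elliptic in the sense of Douglis and Nirenberg, and it
satisfies interior estimates from $H^{s-2}\times H^{s-1}$ to
$H^{s+2}\times H^{s+1}$. For compactly supported $Z$, integration by parts gives
\begin{equation}\label{eq.korn}
 \|\nabla Z\|_{L^2}^2\leq\tfrac12\|\Lie_Z\bar g\|_{L^2}^2+\int\Ric(Z,Z).
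\end{equation}

\section{The Ricci tensor of a collapsing metric}\label{sec.ricci}

It is convenient to rescale by $\lambda^{-1}$, so that the fibres have a fixed
size. Let $P$ be a symmetric $2$-tensor on $N$ that is positive definite on
$\cV$, and let $\cH$ be the $P$-orthogonal complement of $\cV$. Then $P=g+q$,
where $g$ vanishes on $\cH$ and $q$ is horizontal. In the next lemma $g$ need
not be Ricci-flat, and $\gamma$ may have any signature. The superscript $vv$
denotes restriction to $\cV$.

\begin{lemma}\label{lem.ricci}
The Ricci tensor of $G=\lambda^{-1}\pi^*\gamma+P$ is a smooth function of
$\lambda$ and of the $2$-jets of $\gamma$ and $P$, up to $\lambda=0$. For vector
fields $X,Y$ on $B$,
\begin{align}
 \Ric(G)^{vv}&=\Ric(g)-\lambda\bigl(\cT+\tfrac12\nabla^2\tr_\gamma q\bigr)
     +O(\lambda^2),\label{eq.vv}\\
 \Ric(G)(X^h,\cdot)|_\cV&=\divv\theta_X-d\tr\theta_X+O(\lambda),\label{eq.hv}\\
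 \Ric(G)(X^h,Y^h)&=\Ric(\gamma)(X,Y)-(\nabla\tr S)^{\mathrm{sym}}(X,Y)
     -\tr(S_XS_Y)\notag\\
   &\qquad-\tfrac12\Delta q(X,Y)+O(\lambda).\label{eq.hh}
\end{align}
Here $(\nabla\tr S)(X,Y)=X^h\tr S_Y-\tr S_{\nabla_XY}$. The operators
$\nabla^2$, $\divv$, $d$ and $\Delta$ act along the fibres.
\end{lemma}

\begin{proof}
The inverse of $G$ is $g^{-1}+\lambda(\gamma+\lambda q)^{-1}$, where the first
summand is vertical and the second is lifted horizontally. In bundle coordinates
$(x,y)$, the Christoffel symbols of the first kind have a pole in $\lambda$ only
if all three indices belong to the base. Such terms are annihilated by $g^{-1}$.
So the Christoffel symbols of the second kind are smooth in $\lambda$, and the
same holds for the Ricci tensor.

If $q=0$, then $\pi$ is a semi-Riemannian submersion and
\eqref{eq.vv}--\eqref{eq.hh} are O'Neill's formulas \cite[9.36]{Besse}. The
curvature of $\cH$ contributes only to the error terms.

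To find the effect of $q$, use the coordinates $(x/\ep,y)$. Near a given fibre,
$\lambda^{-1}\pi^*\gamma+g$ is then $O(\ep)$-close in $C^2$ to the product of a
flat space with this fibre. The tensor $q$ is a perturbation of size $\ep^2$,
and its derivatives in base directions are $O(\ep^3)$. By \eqref{eq.linric} for
the product, it changes the Ricci tensor by
$-\frac12\ep^2(\Delta q+\nabla^2\tr_\gamma q)+O(\ep^3)$. Returning to $(x,y)$
multiplies each base index by $\ep^{-1}$. Smoothness in $\lambda$ then gives the
stated errors.
\end{proof}

For a family $g$ with its canonical distribution we put $P(g)=g+q$, where $q$ is
the horizontal tensor with fibre average zero and
\begin{equation}\label{eq.q}
 \tfrac12\Delta q(X,Y)=\langle\theta_X,\theta_Y\rangle-\tr(S_XS_Y).
\end{equation}

\begin{defin}
Metrics $G_\lambda=\lambda^{-1}\pi^*\gamma_\lambda+P_\lambda$ are \emph{adapted}
to $(\gamma,g)$ if $\gamma_\lambda$ and $P_\lambda$ are smooth in
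$\lambda\in[0,\lambda_0)$, with $\gamma_0=\gamma$ and $P_0=P(g)$.
\end{defin}

We only consider such metrics over compact subsets of $B$ and for small
$\lambda$. They are then Lorentzian.

\begin{lemma}\label{lem.adapted}
If $G_\lambda$ is adapted to $(\gamma,g)$, then
\[
 \Ric(G_\lambda)=\pi^*\cE_B(\gamma,g)+\lambda E+O(\lambda^2)
 \quad\text{with}\quad \Pi E^{vv}=\cE_M(\gamma,g).
\]
\end{lemma}

\begin{proof}
The value at $\lambda=0$ follows from Lemma~\ref{lem.ricci} and \eqref{eq.q}. By
\eqref{eq.vv},
\[
 E^{vv}=\Ric'(\partial_\lambda P_\lambda^{vv}|_{\lambda=0})-\cT
        -\tfrac12\nabla^2\tr_\gamma q ,
\]
and $\Pi$ annihilates the first and the last term.
\end{proof}

\begin{lemma}\label{lem.bianchi}
Let $G_\lambda$ be adapted to $(\gamma,g)$ and $j\geq0$. Suppose that
$\Ric(G_\lambda)=\lambda^jE+\lambda^{j+1}E_1+O(\lambda^{j+2})$ over an open set
$U\subset B$. Then over $U$ we have:
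\begin{enumerate}[\rm(a)]
\item $\beta(E^{vv})=0$ on every fibre.
\item If $E^{vv}=0$, then $E(X^h,\cdot)|_\cV$ is divergence free on every fibre.
\item If $E=\pi^*e$, then $\cB(e,\Pi E_1^{vv})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a vector field $Z$ with compact support in $N_U$, the contracted Bianchi
identity for $G=G_\lambda$ says
\[
 \int_N\bigl(\Ric(G)\cdot\Lie_ZG^{-1}+(\Ric(G)\cdot G^{-1})\divv_GZ\bigr)
   \,\dvol_G=0 ,
\]
where the dot is the full contraction. We have $G^{-1}=g^{-1}+\lambda a$ with
$\pi_*a=\gamma^{-1}+O(\lambda)$. Moreover $\lambda^{(n+1)/2}\dvol_G$ tends to
$\dvol_\gamma\,\dvol_g$.

If $Z$ is vertical, the lowest order term is the weak form of (a). If $E^{vv}=0$
and $Z=\varphi X^h$ for a function $\varphi$ on $N$, the lowest order term is
$-2\int E(X^h,\nabla^\cV\varphi)$. This gives (b).

In the situation of (c) take $Z=X^h$. Then $\Lie_Zg^{-1}$ is vertical, so it
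pairs to zero with $\pi^*e$. After a change of sign, the integrand is
$\lambda^{j+1}$ times
\[
 \gamma(e,\Lie_X\gamma)+2g(E_1^{vv},\theta_X)
 -(\tr_\gamma e+\tr_gE_1^{vv})\,v^{-1}\divv(vX)+O(\lambda).
\]
Both $\theta_X$ and $g$ lie in $\cK$. So after integration over the fibres we
may replace $E_1^{vv}$ by $\Pi E_1^{vv}$. Integration by parts on $B$ gives (c).
\end{proof}

The last two lemmas, with $j=0$, show that $\cB(\cE(\gamma,g))=0$ for every pair
$(\gamma,g)$. Differentiating at a solution we obtain
\begin{equation}\label{eq.BE}
 \cB\circ\cE'=0 .
\end{equation}

Next we lift variations. Let $G_\lambda$ be adapted to a solution $(\gamma,g)$,
and let $u=(\dot\gamma,\kappa)$ have compact support. The metrics
\begin{equation}\label{eq.Gtau}
 G^\tau_\lambda=G_\lambda+\tau\lambda^{-1}\pi^*\dot\gamma+P(g^\tau)-P(g)
\end{equation}
are adapted to the pair \eqref{eq.var}. By Lemma~\ref{lem.ricci}, their Ricci
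tensor is smooth in $(\tau,\lambda)$.

\begin{lemma}\label{lem.variation}
If $\Ric(G_\lambda)^{vv}=O(\lambda^2)$ over $U$, then over $U$
\[
 \partial_\tau\Ric(G^\tau_\lambda)|_{\tau=0}
   =\pi^*\cE_B'u+\lambda E_u+O(\lambda^2)
 \quad\text{with}\quad \Pi E_u^{vv}=\cE'_Mu .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem.adapted} for each $\tau$ and differentiate. The derivative
of $\Pi$ does not contribute, because $E^{vv}=0$ at $\tau=0$.
\end{proof}

\section{Construction of approximate solutions}\label{sec.approx}

In Sections~\ref{sec.approx} to \ref{sec.energy} we make the assumptions of the
first part of Theorem~\ref{thm.main}.

\begin{proposition}\label{prop.approx}
For every slab $U$ and every $j\geq1$ there are metrics $G_\lambda$ adapted to
$(\gamma,g)$ with $\Ric(G_\lambda)=O(\lambda^j)$ over $U$.
\end{proposition}

\begin{proof}
We prove by induction that we can achieve
\begin{equation}\label{eq.Hj}
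 \Ric(G_\lambda)=\lambda^jE+O(\lambda^{j+1}),\qquad \Pi E^{vv}=0
 \qquad\text{over }U .
\end{equation}
For $j=1$ take $G_\lambda=\lambda^{-1}\pi^*\gamma+P(g)$ and use
Lemma~\ref{lem.adapted}. Now assume \eqref{eq.Hj}.

\emph{Step 1: the massive modes.} Adding $\lambda^jp$ to $P_\lambda$ changes $E$
by the derivative in the direction $p$ of the $\lambda^0$-terms in
\eqref{eq.vv}--\eqref{eq.hh}. We do this three times. Each time $p$ is given by
a fibrewise Green operator, so it is defined on all of $N$. The equations below
hold over $U$.

First let $p$ be vertical with $\Delta_Ep=-2E^{vv}$. This is solvable since
$\Pi E^{vv}=0$. By Lemma~\ref{lem.bianchi}(a) we have
$\nabla^*\nabla\beta(p)=0$, hence $\beta(p)=0$. So $\Ric'(p)=-E^{vv}$, and the
new $E$ satisfies $E^{vv}=0$.

Secondly let $p$ have only a mixed part $\eta_X=p(X^h,\cdot)|_\cV$. To first
order this leaves $g$ unchanged and subtracts $\eta_X$ from $X^h$. So $\theta_X$
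changes by $-\frac12\Lie_{\eta_X}g$, and \eqref{eq.hv} changes by
$\frac12d^*d\eta_X$. The form $E(X^h,\cdot)|_\cV$ is coclosed by
Lemma~\ref{lem.bianchi}(b), and $b_1(M)=0$. We can therefore choose $\eta$ such
that the new $E$ is horizontal.

Thirdly let $p$ be horizontal. It changes $E$ by $-\frac12\Delta p$. So we can
achieve $E=\pi^*e$ for a tensor $e$ on $B$.

\emph{Step 2: the massless modes.} We now have
\[
 \Ric(G_\lambda)=\lambda^j\pi^*e+\lambda^{j+1}E_1+O(\lambda^{j+2})
\]
over $U$. In particular $\Ric(G_\lambda)^{vv}=O(\lambda^2)$. Put
$\rho=\Pi E_1^{vv}$. By Lemma~\ref{lem.bianchi}(c) and
Lemma~\ref{lem.linear}(b) there is a compactly supported $u$ with
$\cE'u=-(e,\rho)$ on $U$. Form $G^\tau_\lambda$ as in \eqref{eq.Gtau}.
Lemmas~\ref{lem.adapted} and \ref{lem.variation} give the Taylor expansion
\[
 \Ric(G^\tau_\lambda)=\Ric(G_\lambda)+\pi^*\cE_B(\gamma^\tau,g^\tau)
   +\tau\lambda E_u+O(\tau^2\lambda+\tau\lambda^2).
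\]
Now set $\tau=\lambda^j$. The resulting metrics are again adapted to
$(\gamma,g)$, and the error term is $O(\lambda^{j+2})$. The coefficient of
$\lambda^j$ is $\pi^*(e+\cE'_Bu)=0$. The term
$\pi^*\cE_B(\gamma^\tau,g^\tau)$ has no vertical part at any order. So the
coefficient of $\lambda^{j+1}$ has vertical part $E_1^{vv}+E_u^{vv}$, whose
projection to $\cK$ is $\rho+\cE'_Mu=0$. This is \eqref{eq.Hj} for $j+1$.
\end{proof}

\section{Construction of solutions to the vacuum constraint equations}
\label{sec.constr}

\subsection{Rescaled frames}\label{sub.frames}

Let $G=G_{\ep^2}$ be adapted to $(\gamma,g)$. We work over a compact subset of
$B$, in the local frames
\begin{equation}\label{eq.frame}
 \ep X_0^h,\dots,\ep X_n^h,\;e_1,\dots,e_m .
\end{equation}
Here $(X_a)$ is $\gamma$-orthonormal with $X_0=\nu$, and $(e_i)$ is vertical and
$g$-orthonormal. Tensors are measured with the Riemannian metric for which these
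frames are orthonormal.

The components of $G$ are smooth in $\ep$ and constant up to $O(\ep^2)$. The
structure functions of the frame are polynomial in $\ep$. They are $O(\ep)$
unless all three indices are vertical. By the Koszul formula we obtain:
\begin{equation}\label{eq.gamma}
 \parbox{0.8\textwidth}{The Christoffel symbols of $G$ are smooth in $\ep$. Up
 to $O(\ep)$ they are those of the fibre if all indices are vertical, and zero
 otherwise.}
\end{equation}
In the coordinates $(x/\ep,y)$ all coefficients are bounded in $C^\infty$,
uniformly in $\ep$. So Sobolev inequalities and interior elliptic estimates hold
with uniform constants on balls of a fixed radius in the slices
$N_{\{t\}\times\Sigma}$. We write $H^s_\ep$ for the Sobolev norms of the metric
induced by $G$ on a slice, and $\|\cdot\|$ for the $L^2$-norm. The part of a
slice over a compact set has volume $O(\ep^{-n})$.

Let $(\bar g,k)$ be the data induced on $N_\Sigma$. For $X$ tangent to $\Sigma$
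we have
\begin{equation}\label{eq.small}
 k=O(\ep),\qquad \nabla k=O(\ep),\qquad \nabla_{\ep X^h}k=O(\ep^2),\qquad
 \Ric(\bar g)=O(\ep^2).
\end{equation}
The first three estimates follow from \eqref{eq.gamma}. The last one follows
from Lemma~\ref{lem.ricci} with $\Sigma$ as the base, since \eqref{eq.vv} and
\eqref{eq.hv} vanish at $\lambda=0$.

\subsection{Correcting the initial data}

Let $U=D(\Omega)\cap\{|t|<T\}$ be a slab. Let $\Omega_0$ and $\Omega_1$ be open
sets with $\overline{\Omega_0}\subset\Omega_1$ and
$\overline{\Omega_1}\subset\Omega$. If $\Sigma$ is compact, all three sets may
be equal to $\Sigma$. Let $G$ be given by Proposition~\ref{prop.approx} with
$j\geq n+5$.

\begin{proposition}\label{prop.constr}
Let $s\geq n+m+3$. For small $\ep$ there is a smooth solution of $\Phi=0$ on
$N_{\Omega_0}$ that differs from $(\bar g,k)$ by at most $C\ep^{2j-4-n/2}$ in
$H^s_\ep\times H^s_\ep$.
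\end{proposition}

We solve for a correction in the image of $\Phi'^*$, as in \cite{CD,CS}. What we
need in addition is a bound that is polynomial in $\ep$.

\begin{lemma}\label{lem.coercive}
For small $\ep$ and all $\xi=(f,Z)$ with compact support in $N_{\Omega_1}$ we
have $\|\xi\|\leq C\ep^{-2}\|\Phi'^*\xi\|$.
\end{lemma}

\begin{proof}
In this proof we multiply the measure by $\ep^n$, so that it converges to
$\dvol_{\sigma_0}\dvol_g$. If the lemma fails, there are a sequence $\ep\to0$
and $\xi_\ep=(f_\ep,Z_\ep)$ with $\|\xi_\ep\|=1$ and
$\|\Phi'^*\xi_\ep\|=o(\ep^2)$.

The first component in \eqref{eq.adjoint}, together with \eqref{eq.korn} and
\eqref{eq.small}, gives $\|\nabla Z_\ep\|\leq C\ep$. By \eqref{eq.gamma}, the
fibrewise covariant derivative of the vertical part of $Z_\ep$ is then $O(\ep)$
in $L^2$. The fibres have no parallel vector fields, so this vertical part is
itself $O(\ep)$ in $L^2$. Hence $\|\nabla_{Z_\ep}k\|\leq C\ep^2$ by
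\eqref{eq.small}. The second component in \eqref{eq.adjoint} now gives
$\|\nabla^2f_\ep\|\leq C\ep^2$. Integration by parts yields
$\|\nabla f_\ep\|\leq C\ep$.

Thus the components of $\xi_\ep$ in the frames \eqref{eq.frame} are bounded in
$H^1$ for a metric that does not depend on $\ep$. Their vertical derivatives and
the vertical part of $Z_\ep$ tend to zero. By Rellich's theorem a subsequence
converges in $L^2$ to the pull-back of a pair $(f,Z)\neq0$ on $\Sigma$, with
support in $\overline{\Omega_1}$. Put $\xi=f\nu+Z$.

Let $u$ have compact support. Let $w_\ep$ be the $\tau$-derivative at $\tau=0$
of the data induced on $N_\Sigma$ by the metrics \eqref{eq.Gtau}. It is bounded
uniformly in $\ep$. By Lemma~\ref{lem.variation}, the frame components of
$\partial_\tau\Ric(G^\tau)|_{\tau=0}$ over $U$ are as follows, up to $O(\ep^3)$:
the horizontal part is $\ep^2\cE_B'u$, the mixed part is zero, and the vertical
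part is $\ep^2E_u^{vv}$. The fibre average of $\tr E_u^{vv}$ is $\tr\cE'_Mu$.
Since $\Ric(G)=O(\ep^{2j})$, the variations of the metric and of the normal give
negligible contributions to the Einstein tensor. Therefore
\[
 \int_\Sigma v\,\cC(\cE'u)(\xi)
 =\lim\ep^{-2}(\Phi'w_\ep,\xi_\ep)_{L^2}
 =\lim\ep^{-2}(w_\ep,\Phi'^*\xi_\ep)_{L^2}=0 .
\]
So $\xi$ is a non-zero KID with compact support. This contradicts
Lemma~\ref{lem.linear}(a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.constr}]
Complete the compactly supported pairs on $N_{\Omega_1}$ in the norm
$\|\Phi'^*\xi\|$. By Lemma~\ref{lem.coercive} and the Riesz theorem, every
$F\in L^2(N_{\Omega_1})$ determines a weak solution of $\Phi'\Phi'^*\xi=F$ with
$\|\xi\|\leq C\ep^{-4}\|F\|$. Choose $\zeta\in C_c^\infty(\Omega_1)$ with
$\zeta=1$ on $\Omega_0$, and put $RF=\zeta\,\Phi'^*\xi$. The uniform interior
estimates show that
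\[
 R\colon H^{s-2}_\ep\times H^{s-1}_\ep\to H^s_\ep\times H^s_\ep
\]
has norm at most $C\ep^{-4}$. On $N_{\Omega_0}$ we have $\Phi'RF=F$.

Write $\Phi((\bar g,k)+w)=\Phi(\bar g,k)+\Phi'w+Q(w)$. On a ball of fixed radius
in $H^s_\ep\times H^s_\ep$, and in the norms just used,
$\|Q(w)-Q(w')\|\leq C(\|w\|+\|w'\|)\|w-w'\|$. Moreover $\Phi(\bar g,k)$ has norm
at most $\delta=C\ep^{2j-n/2}$ on $N_{\Omega_1}$, and $\ep^{-8}\delta\to0$. So
\[
 F\mapsto-\Phi(\bar g,k)-Q(RF)
\]
is a contraction of the ball of radius $2\delta$. For its fixed point,
$(\bar g,k)+RF$ solves the constraint equations on $N_{\Omega_0}$. On this set
$\xi$ solves $\Phi((\bar g,k)+\Phi'^*\xi)=0$. This system is elliptic, as its
linearization is close to $\Phi'\Phi'^*$. Hence the solution is smooth.
\end{proof}

\section{The evolution preserves small errors}\label{sec.energy}

Let $G=G_{\ep^2}$ be adapted to $(\gamma,g)$, and let $\nabla$ be its
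Levi-Civita connection. For a tensor $h$ put
$\|h\|_i(t)=\sum_{l\leq i}\|\nabla^lh\|$. Here the norms are taken on the slice
at time $t$, and $\nabla$ includes the time direction.

For a Lorentzian metric $G+h$, let $V(h)$ be the $(G+h)$-trace of the difference
of the connections of $G+h$ and $G$. Its linearization is $\beta(h)$. Given
$\chi\in C_c^\infty(B)$, we consider the equation
\begin{equation}\label{eq.reduced}
 \Ric(G+h)-\tfrac12\Lie_{V(h)}(G+h)=(1-\chi)\Ric(G).
\end{equation}

\begin{proposition}\label{prop.evol}
Fix $T$, $\chi$, a compact subset of $\Sigma$, and $s\geq n+m+3$. Let smooth
Cauchy data for $h$ be supported over this compact set, and assume
\[
 \delta:=\|h\|_{H^s_\ep}+\|\nabla_{\ep\nu^h}h\|_{H^{s-1}_\ep}
   +\sup_t\|\chi\Ric(G)\|_{s-1}\leq\ep^{2s+3}.
\]
If $\ep$ is small, then \eqref{eq.reduced} has a smooth solution with these data
for $|t|\leq T$. It is supported over a fixed compact set, and
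$\|h\|_s(t)\leq C\ep^{-s-1}\delta$.
\end{proposition}

For the metric $G$ this time interval has length of order $1/\ep$. The standard
energy estimate would therefore lose a factor $e^{C/\ep}$. The next lemma avoids
this loss, and it is the only place where Theorem~\ref{thm.facts}(i) is used.

\begin{lemma}\label{lem.key}
Let $0\leq T'\leq T$, and let $h$ be a symmetric $2$-tensor on $0\leq t\leq T'$,
supported over a fixed compact set. Then for small $\ep$
\[
 \sup_t\|h\|_1\leq C\ep^{-1}\|h\|_1(0)+C\ep^{-2}\sup_t\|\Delta_L^Gh\| .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the form of the operator.} Through its components in the frames
\eqref{eq.frame}, we regard $h$ as a section of the bundle
\[
 \pi^*\textstyle\bigodot^2T^*B\;\oplus\;(\pi^*T^*B\otimes\cV^*)\;\oplus\;
 \bigodot^2\cV^* .
\]
This bundle and its positive definite metric do not depend on $\ep$. We fix a
metric connection $D$ on it and a connection on $TN$, both independent of $\ep$.

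Let $L$ be the fibrewise operator that equals $\nabla^*\nabla$ on the first two
summands and $\Delta_E$ on the third. It is non-negative. Its kernel has
constant rank and consists of the fibrewise constant sections of the first
summand and of $\cK$. In this proof $\Pi$ denotes the orthogonal projection onto
$\ker L$, and $\Pi^\perp=1-\Pi$.

We claim that
\begin{equation}\label{eq.P}
 \cP:=-\ep^{-2}\Delta_L^G=a^{\mu\nu}D_\mu D_\nu-\ep^{-2}L+\ep^{-1}\cA
   +\mathcal O ,\qquad \Pi\cA\Pi=0 .
\end{equation}
Here $a=\ep^{-2}(G^{-1}-g^{-1})$ is a symmetric $2$-vector field on $N$. It is
smooth in $\ep$, and its horizontal part is $\gamma^{-1}+O(\ep^2)$. The operator
$\cA$ is a fibrewise operator of first order that does not depend on $\ep$. The
operator $\mathcal O$ has first order and bounded coefficients.

Indeed, by \eqref{eq.gamma} the coefficients of $\Delta_L^G$ are smooth in
$\ep$, and at $\ep=0$ this operator is $L$. Its principal part is given by
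$G^{-1}=g^{-1}+\ep^2a$. A first derivative along $X_a^h$ carries one factor
$\ep$ from the frame. It carries a second such factor from a Christoffel symbol
or from a non-constant component of $G^{-1}$. So the Taylor expansion in $\ep$
has the form \eqref{eq.P}.

To see that $\Pi\cA\Pi=0$, let $\iota$ be $-1$ on the middle summand and $+1$ on
the other two. The metric $G$ is even in $\ep$. Replacing $\ep$ by $-\ep$ in
\eqref{eq.frame} therefore conjugates $\Delta^G_L$ by $\iota$. It follows that
$\iota\cA\iota=-\cA$. Thus $\cA$ maps $\ker L$ into the middle summand, which is
orthogonal to $\ker L$.

\emph{Step 2: the energy.} Write $h_0=\Pi h$ and $h_\perp=\Pi^\perp h$. Let
$D_t$ be the derivative along $\partial_t^h$, and let $D^\cV$ be the vertical
derivative. We use the measure $\ep^{-n}\dvol_{\sigma_t}\dvol_g$ and put
\[
 \cN^2=\|h\|^2+\|Dh\|^2+\ep^{-2}\bigl(\|h_\perp\|^2+\|D^\cV h_\perp\|^2\bigr).
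\]
Here $Dh$ contains all derivatives and is measured with a metric independent of
$\ep$. Then $\|h\|_1\leq C\cN$ and $\cN\leq C\ep^{-1}\|h\|_1$. We write $\equiv$
for equality up to terms bounded by $C\cN^2$.

As in Kato's adiabatic theorem \cite{Kato}, we use a time derivative that
respects $\ker L$:
\[
 w=\Pi D_th_0+\Pi^\perp D_th_\perp=D_th+\Theta h,\qquad
 \Theta=(2\Pi-1)[D_t,\Pi].
\]
The operators $\Theta$ and $\cA\Pi$ act fibrewise and have smooth kernels. In
particular $\|w\|+\|D(\Theta h)\|+\|D(\cA h_0)\|\leq C\cN$. We now pair each term
of \eqref{eq.P} with $w$. Clearly $(\mathcal Oh,w)\equiv0$.

Let $p,q$ be indices along the slices. The field $a$ is bounded in $C^1$, so
integration by parts gives
\begin{gather*}
 (a^{\mu\nu}D_\mu D_\nu h,w)\equiv
   -\frac d{dt}\Bigl(\tfrac12I-(a^{t\nu}D_\nu h,\Theta h)\Bigr),\\
 I=-(a^{tt}D_th,D_th)+(a^{pq}D_ph,D_qh).
\end{gather*}
Next, $Lh=Lh_\perp$ is orthogonal to $\ker L$, and $[D_t,D^\cV]$ contains only
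vertical derivatives. Hence
\[
 \ep^{-2}(Lh,w)=\ep^{-2}(Lh_\perp,D_th_\perp)
   \equiv\frac d{dt}\Bigl(\tfrac12\ep^{-2}(Lh_\perp,h_\perp)\Bigr).
\]
Finally $\ep^{-1}(\cA h_\perp,w)\equiv0$, and $\Pi\cA\Pi=0$ gives
\[
 \ep^{-1}(\cA h_0,w)=\ep^{-1}(\cA h_0,D_th_\perp)
   \equiv\frac d{dt}\Bigl(\ep^{-1}(\cA h_0,h_\perp)\Bigr).
\]
So for every constant $\Lambda$, the quantity
\[
 \mathbb E=\tfrac12I+\tfrac12\ep^{-2}(Lh_\perp,h_\perp)
  -(a^{t\nu}D_\nu h,\Theta h)-\ep^{-1}(\cA h_0,h_\perp)+\Lambda\|h\|^2
\]
satisfies $\frac{d}{dt}\mathbb E\equiv-(\cP h,w)$.

It remains to see that $\mathbb E$ is coercive. The operator $L$ is
non-negative, and its kernel has constant rank. Thus
\[
 (Lh_\perp,h_\perp)\geq c\bigl(\|h_\perp\|^2+\|D^\cV h_\perp\|^2\bigr)
\]
with a uniform $c>0$. Moreover $I\geq c\|Dh\|^2-C\|D^\cV h\|^2$, and
$\|D^\cV h\|\leq\|D^\cV h_\perp\|+C\|h\|$. The third and fourth terms of
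$\mathbb E$ are bounded by $C\cN\|h\|$. So if $\Lambda$ is large and $\ep$ is
small, then $\mathbb E$ is uniformly equivalent to $\cN^2$. Gr\"onwall's
inequality gives $\sup\cN\leq C\cN(0)+C\sup\|\cP h\|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.evol}]
By time reversal it suffices to consider $t\geq0$. Let $R$ denote the curvature
of $G$. It is bounded with all its derivatives, uniformly in $\ep$. Equation
\eqref{eq.reduced} has the form
\begin{equation}\label{eq.wave}
 (G+h)^{\mu\nu}\nabla_\mu\nabla_\nu h=R*h+Q(h,\nabla h)+2\chi\Ric(G).
\end{equation}
Here $Q$ is at least quadratic and has uniformly bounded coefficients. The part
of the equation that is linear in $h$ is $-\Delta^G_Lh$.

By the standard theory \cite{Ringstrom}, a smooth solution exists for a short
time. It can be continued as long as $\|h\|_s$ stays small. The equation gives
$\|h\|_s(0)\leq C\delta$.

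Suppose that $\mathsf X:=\sup_{[0,T']}\|h\|_s\leq\ep$. The causal vectors of
$G+h$ then project to vectors that are $O(\ep)$-close to the causal cone of
$\gamma$. By finite speed of propagation, $h$ stays supported over a fixed
compact set. By the Sobolev inequality we have
$\|\Delta_L^Gh\|\leq C(\delta+\mathsf X^2)$. Lemma~\ref{lem.key} yields
\begin{equation}\label{eq.low}
 \sup\|h\|_1\leq C\ep^{-2}(\delta+\mathsf X^2).
\end{equation}

Now let $1\leq i\leq s-1$ and $z=\nabla^ih$. We differentiate \eqref{eq.wave}
$i$ times. Commuting derivatives produces curvature terms that contain at most
$i$ derivatives of $h$. All remaining new terms are at least quadratic and
contain at most $i+1$ derivatives on each factor. Since $s\geq n+m+3$, we get
\[
 \|(G+h)^{\mu\nu}\nabla_\mu\nabla_\nu z\|\leq C(\|h\|_i+\delta+\mathsf X^2).
\]
Let $Y=\ep\partial_t^h$, and consider the usual energy current
\[
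 J^\mu=(G+h)^{\mu\nu}(\nabla_\nu z\cdot\nabla_Yz)
   -\tfrac12Y^\mu(G+h)^{\nu\omega}(\nabla_\nu z\cdot\nabla_\omega z),
\]
where the dot is our positive definite inner product. Its flux $\mathbb E_i$
through a slice is equivalent to $\|\nabla z\|^2$. By \eqref{eq.gamma}, the
covariant derivatives of $Y$ and of the inner product are $O(\ep)$. Also
$|\nabla h|\leq C\ep$. Since $Yt=\ep$, the divergence theorem gives
\[
 \frac d{dt}\mathbb E_i\leq C\,\mathbb E_i
   +C\ep^{-1}(\|h\|_i+\delta+\mathsf X^2)\,\mathbb E_i^{1/2}.
\]
Hence $\sup\|h\|_{i+1}\leq C\ep^{-1}(\sup\|h\|_i+\delta+\mathsf X^2)$. Starting
from \eqref{eq.low} we obtain
\[
 \mathsf X\leq C_1\ep^{-s-1}(\delta+\mathsf X^2),
\]
where $C_1$ does not depend on $T'$.

Suppose that $\mathsf X\leq2C_1\ep^{-s-1}\delta$. Then
$\mathsf X\leq2C_1\ep^{s+2}\leq\ep$ and
$C_1\ep^{-s-1}\mathsf X\leq2C_1^2\ep\leq\frac14$. The last estimate therefore
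improves the bound to $\mathsf X\leq\frac43C_1\ep^{-s-1}\delta$. By continuity
the solution exists up to time $T$ and satisfies this bound.
\end{proof}

\section{From wave maps to vacuum spacetimes}\label{sec.main}

We can now state the full result. The $C^s$- and $C^\ell$-norms in it do not
depend on $\ep$.

\begin{mainconstruction}\label{mainconstr}
Let $(\gamma,g)$ and $\Sigma$ be as in the first part of
Theorem~\ref{thm.main}. Let $K\subset B$ be compact. Let $\Omega_0\subset\Sigma$
be open and relatively compact, containing all points of $\Sigma$ that are
causally related to $K$. Let $\ell\in\N$ and $p\geq2$.

Then there are integers $r$ and $s$, symmetric tensors $Q_1,\dots,Q_{p-1}$ on
$N$, and for all small $\ep$ a smooth solution $d_\ep$ of the vacuum constraint
equations on $N_{\Omega_0}$ with the following property. Let $d$ be any smooth
solution of the vacuum constraint equations on $N_{\Omega_0}$ with
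$\|d-d_\ep\|_{C^s}\leq\ep^r$. Then the maximal globally hyperbolic vacuum
development of $d$ contains a region that can be identified with a neighbourhood
of $N_K$, and there its metric is
\[
 \pi^*\gamma+\sum_{i=1}^{p-1}\ep^{2i}Q_i+O(\ep^{2p})\qquad\text{in }C^\ell(N_K).
\]
The tensor $Q_1-g$ is horizontal, and the error is uniform in $d$.
\end{mainconstruction}

\begin{proof}
We enlarge $K$ slightly, so that it is enough to argue over $K$. Let $K^*$ be
the union of $K$ and all causal curves joining $K$ to $\Sigma$. This set is
compact. Choose $\Omega_1$ and a slab $U=D(\Omega)\cap\{|t|<T\}$ as in
Section~\ref{sec.constr}, with $K^*\subset U$. Choose an open set $O\supset K^*$
with $\overline O\subset U$ and $\overline O\cap\Sigma\subset\Omega_0$. Let
$\chi\in C_c^\infty(U)$ be equal to $1$ on $O$.

Put $s=n+m+3+\ell$. Let $G=G_{\ep^2}$ be given by
Proposition~\ref{prop.approx}, for a large $j$ that we fix below. Let $d_\ep$ be
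the solution from Proposition~\ref{prop.constr}, with its metric multiplied by
$\ep^2$ and its second fundamental form by $\ep$. Given $d$, we undo this
scaling. We then multiply its difference from $(\bar g,k)$ by a fixed cut-off
function that is supported in $\Omega_0$ and equals $1$ on $O\cap\Sigma$. We
obtain smooth data on $N_\Sigma$ that solve the constraints over $O\cap\Sigma$.

We choose Cauchy data for $h$ in the usual way. The metric $G+h$ induces the
given data, it has the same lapse and shift as $G$ on $N_\Sigma$, and the
remaining normal derivatives are determined by $V(h)=0$. The $H^s_\ep$-norms and
the fixed $C^s$-norms differ by powers of $\ep$ that depend only on $n$ and $s$.
So the number $\delta$ in Proposition~\ref{prop.evol} satisfies
\[
 \delta\leq C\ep^{-c}(\ep^{2j}+\ep^r),
\]
where the exponent $c$ does not depend on $j$ or $r$. We take $j$ and $r$ so
large that Proposition~\ref{prop.evol} applies and gives $h=O(\ep^{2p})$ in the
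fixed $C^\ell$-norm.

Over $O$ we have $\Ric(G+h)=\frac12\Lie_V(G+h)$. By the Bianchi identity, $V$
solves a homogeneous linear wave equation there. Over $O\cap\Sigma$ it vanishes,
and the constraint equations imply that its normal derivative vanishes as well,
see \cite[Chapter~14]{Ringstrom}. The projected light cones of $G+h$ converge to
those of $\gamma$. By the limit curve theorem, for small $\ep$ every
inextendible causal curve through $N_K$ stays in $N_O$ until it meets
$N_\Sigma$. So $N_K$ lies in the domain of dependence of $N_{O\cap\Sigma}$ in
$N_O$. On this domain $V=0$ and $\Ric(G+h)=0$.

Thus $\ep^2(G+h)$ is a vacuum development of the restriction of $d$. The tensors
$Q_i$ are the Taylor coefficients of
$\lambda G_\lambda=\pi^*\gamma_\lambda+\lambda P_\lambda$. In particular
$Q_1=P(g)+\pi^*\partial_\lambda\gamma_\lambda|_{\lambda=0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
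The first part is the case $p=2$ and $d=d_\ep$ of the main construction.

For the converse, write
$\lambda^{-1}G_\ep=\lambda^{-1}\pi^*\gamma+g+q+\lambda p_\lambda$, where
$p_\lambda$ is bounded in $C^2$. We apply Lemma~\ref{lem.ricci}. Averaging
\eqref{eq.hh} over the fibres and letting $\lambda\to0$ gives $\cE_B=0$.
Equation \eqref{eq.vv} gives
\[
 \Ric'(p_\lambda^{vv})-\cT-\tfrac12\nabla^2\tr_\gamma q=O(\lambda).
\]
Applying $\Pi$ and letting $\lambda\to0$ gives $\cE_M=0$.
\end{proof}

\begin{example}
Let $B$ be an open part of Minkowski space, and let the family depend only on a
null coordinate $z$. Then $\cE_M=0$ holds automatically, and $\cE_B=0$ is the
ordinary differential equation
$(\log v)''+\langle\theta_{\partial_z},\theta_{\partial_z}\rangle=0$. The metric
$\pi^*\gamma+\ep^2P(g)$ is then already Ricci-flat. Up to a flat factor, these
are the vacuum pp-waves of \cite{AGK}, which arise from curves in $\Mod(M)$ as in
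\cite{AKM}.
\end{example}

\begin{example}
Let $c\colon I\to\Mod(M)$ be a geodesic of unit speed. Let
$(\tilde\gamma,\varphi)$ solve the Einstein equations with a massless scalar
field, that is $\Ric(\tilde\gamma)=d\varphi^2$ and $\Box\varphi=0$, where
$\varphi$ takes values in $I$. Then $\phi=c\circ\varphi$ solves \eqref{eq.EW}.
It comes from a family, since $c$ lifts to a curve of metrics. For instance, we
may take $\Sigma=\R^n$ and
\[
 \tilde\gamma=-dt^2+t^{2/n}dx^2,\qquad \varphi=\sqrt{\tfrac{n-1}{n}}\,\log t .
\]
We obtain vacuum spacetimes in which the fibres follow any given compact
geodesic segment of the moduli space, up to an error $O(\ep^2)$.
\end{example}

\begin{rem}
If $\Sigma$ is closed, we may take $K=[-T,T]\times\Sigma$ for any $T$ and
$\Omega_0=\Sigma$. The vacuum spacetimes then have the closed Cauchy
hypersurface $N_\Sigma$, which may be a non-trivial bundle. In all cases a
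diagonal argument gives Ricci-flat metrics $G_\ep$ on open sets that exhaust
$N$, such that $G_\ep\to\pi^*\gamma$ and $\ep^{-2}G_\ep^{vv}\to g$ in
$C^\infty_{\mathrm{loc}}$.
\end{rem}

\begin{rem}
We make no statement about infinite time for fixed $\ep$, or about degenerating
fibres. We have not tried to optimize $r$. Some condition on the size of the
perturbations has to be expected, because massive modes of amplitude $\ep$ carry
energy of order one and should appear in the limit as additional matter.
\end{rem}

\appendix

\section{The reduced system as an Einstein--wave map system}\label{app.wave}

We equip $\Mod(M)$ with the Riemannian metric
\[
 \mathsf G(\kappa,\kappa)=\tfrac14\langle\kappa,\kappa\rangle
   +\tfrac1{4(n-1)}(\tr\kappa)^2,\qquad\kappa\in\cK_g .
\]
Put $\psi=\log v$. Since $d\phi=2\theta$, we have
$\phi^*\mathsf G=\langle\theta,\theta\rangle+\frac1{n-1}d\psi^2$. From
\eqref{eq.defE} we get $\tr\cE_M=-\Box\psi-|d\psi|^2$. The formula for the Ricci
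tensor under a conformal change now gives
\begin{equation}\label{eq.conf}
 \Ric(\tilde\gamma)-\phi^*\mathsf G=\cE_B+\tfrac1{n-1}(\tr\cE_M)\,\gamma .
\end{equation}

Next vary $g$ in a compactly supported direction $\kappa\in\Gamma(\cK)$, keeping
$\tilde\gamma$ fixed. This fixes $v\,\gamma^{-1}\dvol_\gamma$. The variation of
$S_X$ is
\[
 \tfrac12\Lie_{X^h}(g^{-1}\kappa)+[S_X,g^{-1}\kappa]+g^{-1}\Lie_Zg ,
\]
where the vertical field $Z$ accounts for the change of $\cH$. The last two
terms do not contribute to the variation of
$\gamma^{ab}\langle\theta_{X_a},\theta_{X_b}\rangle$. The measure
$v^{-1}\dvol_g$ is preserved by the variation and by horizontal lifts, because
all traces are constant on the fibres. Integration by parts shows that the
variation of $\int|d\phi|^2\dvol_{\tilde\gamma}$ is
$4\int v\,\mathsf G(\cE_M,\kappa)\,\dvol_\gamma$. Therefore
\begin{equation}\label{eq.tension}
 \cE_M=-\tfrac12v^{2/(n-1)}\tr_{\tilde\gamma}\nabla d\phi .
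\end{equation}
By \eqref{eq.conf} and \eqref{eq.tension}, system \eqref{eq.EW} is equivalent to
$\cE=0$.

The trace reversal of \eqref{eq.conf} is
$\cE_B-\frac12(\tr\cE_B+\tr\cE_M)\gamma$. So up to a positive factor, $\cC(\cE)$
is the usual constraint expression
\begin{equation}\label{eq.redconstr}
 \Phi(\tilde\sigma,\tilde k)
 -\bigl(\tfrac12(|\phi_1|^2+|d\phi_0|^2),\;\mathsf G(\phi_1,d\phi_0)\bigr),
\end{equation}
where $(\tilde\sigma,\tilde k,\phi_0,\phi_1)$ are the Cauchy data of
$(\tilde\gamma,\phi)$ on $\Sigma$.

\section{Solving the linearized reduced system}\label{app.linear}

Here we prove Lemma~\ref{lem.linear}. Let $\Psi$ be the linearization of
\eqref{eq.redconstr}. Up to positive factors, the KIDs are the weak solutions of
$\Psi^*\xi=0$. Two components of $\Psi^*$ agree with \eqref{eq.adjoint} up to
terms of order zero, and the others have order at most one. So $\Psi\Psi^*$ is
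elliptic in the sense of Douglis and Nirenberg, and KIDs are smooth.

(a) For a KID $\xi=(f,Z)$, the equations express $\Lie_Z\tilde\sigma$ linearly
through $\xi$, and $\nabla^2f$ linearly through $\xi$ and $\nabla Z$.
Differentiating the first equation expresses $\nabla^2Z$ linearly through $\xi$
and $\nabla\xi$. So the $1$-jet of $\xi$ satisfies a linear ordinary
differential equation along every curve. If $\Sigma$ is non-compact, a KID with
compact support therefore vanishes. If $\Sigma$ is compact, this holds by
assumption.

(b) Let $U=D(\Omega)\cap\{|t|<T\}$. Choose a relatively compact open set
$\Omega'\supset\overline\Omega$. For $\xi$ supported in $\Omega'$,
\eqref{eq.adjoint} and \eqref{eq.korn} give
\[
 \|f\|_{H^2}+\|Z\|_{H^1}\leq C(\|\Psi^*\xi\|_{L^2}+\|\xi\|_{L^2}).
\]
By (a) and Rellich's theorem, the last term can be omitted. The Riesz theorem and
elliptic regularity then solve $\Psi\Psi^*\xi=F$ smoothly on $\Omega'$, for any
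smooth $F$ on $\Sigma$. Hence we can prescribe the $1$-jet of
$u=(\dot\gamma,\kappa)$ along $\Sigma$ such that $\cC(\cE'u)=\cC(e,\rho)$ on
$\Omega$. The components $(\nabla_\nu\dot\gamma)(\nu,\cdot)$ do not affect the
induced Cauchy data. We choose them such that $\cB u=0$ along $\Sigma$.

For a vector field $w$ on $B$ put $\cD w=(\Lie_w\gamma,0)$. By
\eqref{eq.linric}, \eqref{eq.defE} and \eqref{eq.tension}, the operator
$\cE'-\frac12\cD\cB$ has principal part $-\frac12\Box$. Here we use that the
variation of $\log v$ is $\frac12\tr\kappa$. The operator $\cB\cD$ has principal
part $\Box$. We solve the linear wave equation
\[
 \bigl(\cE'-\tfrac12\cD\cB\bigr)u=(e,\rho)
\]
on $B$ with the chosen data \cite{Ringstrom}, and we put $w=\cB u$.

By \eqref{eq.BE} we have $\cB\cD w=0$ on $U$. On $\Omega$ we have $w=0$ and
$\cC(\cD w)=0$. Where $w$ vanishes along $\Sigma$, we have
$\cC(\cD w)=\nabla_\nu w$. So $w$ has vanishing Cauchy data on $\Omega$, and
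$w=0$ on $U$. Thus $\cE'u=(e,\rho)$ on $U$. Finally we multiply $u$ by a
compactly supported function that equals $1$ on $\overline U$. \qed

\end{document}
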